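\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\Dt{\partial_t}
\def\eb{\varepsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\Ree{\operatorname{Re}}
\def\Imm{\operatorname{Im}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Non-existence of inertial manifolds on a 2D torus]{Non-existence of inertial manifolds for the prepared 2D Navier-Stokes equations with a stationary force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\beg{document}
\begin{abstract}
A smooth time-independent force on the square torus is constructed for which the two-dimensional Navier-Stokes equations, cut off outside of an absorbing ball as by Foias, Sell and Temam, have no inertial manifold. For every cut-off function this holds for all but countably many viscosities in a prescribed interval. Nothing is assumed about the dimension, the Lipschitz constant, the rate of attraction or the normal hyperbolicity of the manifold. A similar result is obtained for the 3D Leray-$\alpha$ and Navier-Stokes-$\alpha$ models.
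\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The two-dimensional Navier-Stokes equations (NSE)
\begin{equation}\label{nse}
\Dt u-\nu\Delta u+(u\cdot\nabla)u+\nabla p=f,\qquad \nabla\cdot u=0,
\end{equation}
are globally well-posed and have a global attractor of finite fractal dimension, see \cite{Tem}. Here $u$ is the velocity, $p$ is the pressure, $\nu>0$ is the viscosity and $f$ is a time-independent force. We consider \eqref{nse} on the square torus, with $u$ and $f$ of zero mean. It is an old question whether the long-time dynamics of \eqref{nse} is governed by a closed system of ODEs for finitely many Fourier modes.

Foias, Sell and Temam \cite{FST} gave this question a precise form. One first switches off the non-linearity outside of an absorbing ball, which does not affect the long-time dynamics. This gives the \emph{prepared} equation
\begin{equation}\label{fst}
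\Dt u+\nu Au+\theta(\|Au\|)\big(B(u,u)-f\big)=0,
\end{equation}
where $A$ is the Stokes operator, $B$ is the inertial term and $\theta$ is a cut-off function. One then looks for an inertial manifold (IM) of \eqref{fst}, that is, for an invariant and exponentially attracting Lipschitz graph over the first $N$ Fourier modes.

An IM exists if the spectrum of $A$ has a sufficiently large gap, see \cite{FST,Tem,Zel}, or if the spatial averaging principle of Mallet-Paret and Sell \cite{MPS} applies. Neither condition holds for the NSE, since $B$ loses a derivative. They do hold for several regularized systems. In particular, IMs were obtained for the modified Leray-$\alpha$ model on the 2D torus in \cite{HGT} and on the 3D torus by Kostianko \cite{K}, and for hyperviscous equations in \cite{GG,Guo}. For scalar equations in one space dimension the loss of a derivative can be overcome, see \cite{KZ1,Kuk}. For the NSE the problem has remained open. The approach through the Kwak transform contains an error, see \cite{KZ2}. The existence theorem stated in the preprint \cite{LS} uses that a truncation of $B$ is Lipschitz continuous in $L^2$, which is incompatible with the first order term in the linearization at a non-zero equilibrium.

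Counterexamples are known for other equations. They include reaction-diffusion equations without normally hyperbolic IMs \cite{MPSS}, abstract and non-local equations without $C^1$ or Lipschitz IMs \cite{EKZ,Rom1,Rom2}, and 1D reaction-diffusion-advection systems \cite{KZ1}. In all of them the non-linearity is designed for the purpose. In \eqref{nse} only the force is at our disposal.

In this paper we show that the problem of \cite{FST} has a negative answer for the NSE. Given a compact interval of viscosities, we construct a $C^\infty$ shear force $f=\nu g$ such that, \emph{for every cut-off function $\theta$ and all but countably many $\nu$ in the interval, equation \eqref{fst} has no inertial manifold of any dimension}, see Theorem \ref{main}. The manifold is only required to be an invariant Lipschitz graph containing the attractor. The result covers a wider class of preparations, described in Definition \ref{adm}. Its limits should be stated as well. It concerns global graphs and preparations which are linear near infinity, so it does not cover the Fourier truncation of \cite{K}. It does not exclude a cut-off specially tuned to one value of $\nu$. It also does not claim that the attractor of \eqref{nse} lies in no finite-dimensional Lipschitz manifold.

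The idea of the proof is as follows. An invariant Lipschitz graph is flat near infinity. Therefore it contains a trajectory of shear flows which comes from infinity and converges to the laminar equilibrium. Along this trajectory the linearized equation splits into one-dimensional Orr-Sommerfeld problems. One of them has a real structure, and the graph has \emph{odd} dimension in it. We show that the corresponding tangent plane is eventually governed by non-real eigenvalues only. Hence it rotates forever and cannot remain a graph over the Fourier modes. The use of parity and non-real eigenvalues as an obstruction is due to Romanov \cite{Rom1,Rom2}. His argument needs equilibria without real stable eigenvalues, whereas ours has infinitely many of them. The main difficulty is thus to prove that the tangent plane cannot land on a real eigenvector, although the cut-off region through which it passes is arbitrary. We do this by analytic continuation in the Reynolds number. For imaginary Reynolds numbers the problem is almost self-adjoint and the order of the eigenvalues is preserved. We then return to the real axis, keeping the relevant eigenvalues under control by complex scaling \cite{AC,Dav}. For the spectrum of the Orr-Sommerfeld operator at large Reynolds numbers, see also \cite{Shk}.

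The paper is organized as follows. Section 2 contains the notation and the definitions. In Section 3 we construct the laminar flow and prove the spectral estimates. The rotation argument is given in abstract form in Section 4. In Section 5 we prove the main result and discuss the 3D Leray-$\alpha$ and Navier-Stokes-$\alpha$ models.

\section{Preliminaries}

Let $\T^2=[-\pi,\pi]^2$ with coordinates $(x,y)$, and let $H$ be the space of real, square integrable, divergence free vector fields with zero mean. We write $A=-\Delta$ for the Stokes operator, $H^s:=D(A^{s/2})$, and $B(u,v)$ for the Leray projection of $(u\cdot\nabla)v$. We fix any $s\ge1$ and use $H^s$ as the phase space. The map $B:H^s\times H^s\to H^{s-3/2}$ is bounded. The eigenvalues $\lambda_1\le\lambda_2\le\dots$ of $A$ are the numbers $k^2+j^2$ with $(k,j)\in\mathbb Z^2\setminus\{0\}$. We denote by $P_N$ the orthoprojector to the first $N$ eigenvectors and set $Q_N:=1-P_N$. The case $\lambda_N=\lambda_{N+1}$ is allowed.

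Let $\Gamma$ be the group generated by the shifts in $x$ and the isometries
$$
(x,y)\mapsto(x,-y),\qquad (x,y)\mapsto(-x,y+\pi).
$$
It acts on vector fields and commutes with $A$ and $B$. The space $\Sigma\subset H^s$ of $\Gamma$-invariant fields consists of the shear flows $(U(y),0)$ with
\begin{equation}\label{sym}
U(-y)=U(y),\qquad U(y+\pi)=-U(y).
\end{equation}
Such a profile $U$ is a series in $\cos py$ with odd $p$, and $B(v,v)=0$ for all $v\in\Sigma$. We take a smooth $u_*\in\Sigma$ and set $g:=Au_*$ and $f:=\nu g$, so that $u_*$ is an equilibrium for every $\nu$. After a rescaling of time, the prepared equation takes the form
\begin{equation}\label{prep}
\Dt u+Au+\nu^{-1}F(u)=\chi(\|u\|_{H^s})\,g.
\end{equation}

\begin{definition}\label{adm}
A pair of globally Lipschitz maps $F:H^s\to H^{s-3/2}$ and $\chi:\R_+\to[0,1]$ is an \emph{admissible cut-off} if, for some $R'>R>\|u_*\|_{H^s}$, the following conditions hold:

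1. If $\|u\|_{H^s}\le R$, then $F(u)=B(u,u)$ and $\chi(\|u\|_{H^s})=1$.

2. If $\|u\|_{H^s}\ge R'$, then $F(u)=0$. Either $\chi\equiv1$, or $\chi=0$ on $[R',\infty)$.

3. At every $v\in\Sigma$, the map $F$ vanishes and is differentiable. The derivative $F'(v)$ commutes with $\Gamma$ and depends continuously on $v\in\Sigma$.
\end{definition}

For example, $F(u)=\theta(u)B(u,u)$ is admissible for \emph{any} Lipschitz functional $\theta$ which equals $1$ in the inner ball and $0$ outside of the outer one. Indeed, $F'(v)w=\theta(v)(B(v,w)+B(w,v))$ for $v\in\Sigma$. This includes \eqref{fst}, with $s=2$. Another example is $F(u)=B(W(u),W(u))$, where $W$ is a $\Gamma$-equivariant Lipschitz $C^1$ map equal to the identity in the inner ball and to zero outside of the outer one.

For an admissible cut-off, equation \eqref{prep} generates a semigroup $S(t)$ in $H^s$ which has a global attractor, see \cite{Hen,Tem}.

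\begin{definition}\label{im}
A set $\mathcal M\subset H^s$ is an \emph{inertial manifold} for \eqref{prep} if:

1. $\mathcal M=\{p+\Phi(p):\,p\in P_NH\}$ for some $N$ and some Lipschitz continuous map $\Phi:P_NH\to Q_NH^s$;

2. $S(t)\mathcal M\subset\mathcal M$ for all $t\ge0$;

3. $\mathcal M$ contains the global attractor.
\end{definition}

Usually one requires that $\mathcal M$ attracts bounded sets exponentially. This implies the third condition, which is all that we need.

We now describe the linearization at a shear flow. For an integer $k\ge1$, consider the perturbations $w$ whose vorticity has the form
\begin{equation}\label{class}
\operatorname{curl}w=\Ree\big(a(y)e^{ikx}\big).
\end{equation}
A real linear operator which commutes with $\Gamma$ preserves this form and acts on $a$ in a complex linear way. It preserves the spaces of even and of odd functions $a\in L^2(-\pi,\pi)$, which we call the two \emph{sectors}. It also commutes with the conjugation
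$$
(\mathcal Ja)(y):=\overline{a(y+\pi)}.
$$
The functions $i^j\cos jy$, $j\ge0$, and $i^j\sin jy$, $j\ge1$, are $\mathcal J$-invariant orthogonal bases of the sectors. For $v=(U,0)$, the operator $B(v,\cdot)+B(\cdot,v)$ acts on $a$ as $ik(U+U''G_k)$, where $G_k:=(k^2-\partial_y^2)^{-1}$. This leads to the Orr-Sommerfeld operator
\begin{equation}\label{os}
L_k(\mu):=k^2-\partial_y^2+i\mu k\,(U+U''G_k)
\end{equation}
on $2\pi$-periodic functions. The Reynolds number $\mu$ will be allowed to be complex. Since the linearized equation is $\Dt a+L_k(\mu)a=0$, the unstable eigenvalues are those with negative real part. We use the perturbation theory of isolated eigenvalues \cite{Kato} without further reference. From now on $\|\cdot\|$ is the $L^2$-norm.

\section{Spectral estimates}

In this section we construct the profile $U$ and study the spectrum of \eqref{os}. The profile will be quadratic near its maximum, linear near its zeros, and will contain a thin unstable layer. The only role of the layer is to exclude manifolds of small dimension. It is a smooth version of Rayleigh's classical example, see \cite{DR}.

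\begin{lemma}\label{ray}
There is a non-increasing $h\in C^\infty(\R)$, with $h(\eta)=\mp1$ for $\pm\eta\ge1$, such that the operator $\mathcal R:=i(h+h''G)$ in $L^2(\R)$, where $G:=(1-\partial_\eta^2)^{-1}$, has an isolated eigenvalue $\sigma_0$ with $\Ree\sigma_0<0$. The eigenfunction is smooth and supported in $[-1,1]$.
\end{lemma}
\begin{proof}
For non-real $c$, the number $ic$ is an eigenvalue if the equation
\begin{equation}\label{bs}
\psi(\eta)+\frac12\int e^{-|\eta-\eta'|}\,\frac{h''(\eta')\psi(\eta')}{h(\eta')-c}\,d\eta'=0
\end{equation}
has a non-zero solution, and the eigenfunction is $h''\psi/(h-c)$. Let first $h=-2\eta$ for $|\eta|\le\frac12$ and $h=\mp1$ for $\pm\eta\ge\frac12$. Then $h''=2\delta_{1/2}-2\delta_{-1/2}$. In terms of $\psi_\pm:=\psi(\pm\frac12)/(1\pm c)$, equation \eqref{bs} reads $c\psi_+=e^{-1}\psi_-$, $-c\psi_-=e^{-1}\psi_+$. It has a non-zero solution exactly for $c=\pm i/e$.

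We now mollify $h$ at a scale $\delta$. The integral operator in \eqref{bs} is compact in the H\"older space $C^{1/2}[-1,1]$ and analytic in $c$, and the mollification changes it by $O(\delta^{1/2})$ in norm. Hence a non-zero solution persists for some $c$ close to $i/e$. The eigenvalue is isolated because $\mathcal R$ is a compact perturbation of a skew-adjoint operator.
\end{proof}

We define all profiles on $[0,\frac\pi2]$ and extend them by \eqref{sym}. Fix a smooth function $U_0$ such that
$$
U_0=2-y^2\ \text{ on }[0,0.2],\qquad U_0=1\ \text{ on }[0.6,1.2],\qquad U_0=\tfrac\pi2-y\ \text{ on }[1.4,\tfrac\pi2],
$$
and $U_0'<0$ on $(0,\frac\pi2]\setminus[0.6,1.2]$. Fix also $\kappa\in C_0^\infty(0.4,1.4)$ equal to $1$ on $[0.5,1.3]$. For large $b$ and an integer $m\ge b^2$ we set
\begin{equation}\label{prof}
U(y):=U_0(y)+\frac b{m^2}\,\kappa(y)\,h\big(m(y-0.9)\big)+V(y).
\end{equation}
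Here $V$ is a smooth function supported in $[0.25,0.35]$ with $\|V\|_{C^2}\le1/m$. It will be chosen in Proposition \ref{indep}, and until then it is arbitrary. The constants $c$ and $C$ in this section do not depend on $b$, $m$, $V$, $k$ or $\mu$. For large $b$, the profile $U$ is non-increasing on $[0,\pi]$ and
\begin{equation}\label{bounds}
\|U-U_0\|_{C^1}\le Cb/m,\qquad |U''|\le Cb.
\end{equation}
Moreover, $|U''|\le C$ outside of the four \emph{layers}, that is, of the $1/m$-neighbourhoods of the points $\pm0.9$ and $\pi\pm0.9$.

\begin{lemma}\label{unst}
There is $R_0$ such that, if $b\ge R_0$ and $\mu\ge R_0m^3/b$, then $L_m(\mu)$ has an eigenvalue with negative real part.
\end{lemma}
\begin{proof}
Let $\eta=m(y-0.9)$ and $U=1+bm^{-2}v(\eta)$. Then
$$
L_m(\mu)=i\mu m+\frac{\mu b}m\,\mathcal R_*,\qquad \mathcal R_*:=\frac{m^3}{\mu b}(1-\partial_\eta^2)+i(v+v''G),
$$
where $\mathcal R_*$ and $G$ now act on the circle of length $2\pi m$. Assume that the assertion fails along a sequence with $b\to\infty$ and $m^3/(\mu b)\to0$. Let $\mathcal C\subset\{\Ree\sigma<0\}$ be a circle centered at $\sigma_0$ which contains no eigenvalue of $\mathcal R$.

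We claim that the resolvents of $\mathcal R_*$ are uniformly bounded on $\mathcal C$. Otherwise, along a subsequence, there are $\sigma_n\to\sigma$ in $\mathcal C$ and $a_n$ with $\|a_n\|=1$ and $\|(\mathcal R_*-\sigma_n)a_n\|\to0$. We take the real part of the inner product with $a_n$. Since $|v''|\le C/b$ outside of the layers and $|v''|\le C$ everywhere, we find that the $L^2$-norm of $Ga_n$ on one of the layers stays away from zero. We center the variable $\eta$ at this layer and pass to a locally weak limit $a\in L^2(\R)$. Then $Ga_n\to Ga$ locally uniformly, so $a\ne0$. Near the layers at $y=\pm0.9$ we have $v=h(\pm\eta)$. Hence $(\mathcal R-\sigma)a=0$ up to a reflection, which is impossible. Near the other two layers $v=-2m^2/b+O(1)$. Dividing the equation by $m^2/b$, we get $a=0$, which is impossible too. The claim is proved.

By assumption, $\mathcal R_*$ has no eigenvalues inside $\mathcal C$. By the maximum principle, its resolvents are then uniformly bounded at $\sigma_0$. However, the eigenfunction $a_0$ from Lemma \ref{ray} satisfies $\|(\mathcal R_*-\sigma_0)a_0\|\to0$. This contradiction proves the lemma.
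\end{proof}

In the next estimates $k\ge m/2$, and $m$ is sufficiently large in terms of $b$. We use complex deformations of the following kind. If $a$ is an eigenfunction of \eqref{os}, then the pair $a$, $\psi=G_ka$ solves a linear system of ODEs. On an interval where $U$ is a polynomial, both functions are therefore restrictions of entire functions. Let $Y(t)$, $t\in[-\pi,\pi]$, be a smooth complex curve with $Y'\ne0$, such that $Y(t)=t$ outside of a compact subset of such open intervals. Then $\tilde a=a\circ Y$ and $\tilde\psi=\psi\circ Y$ are smooth and periodic, and $\tilde a\not\equiv0$. They solve the same equations with $\partial_y=(Y')^{-1}\partial_t$ and with $U$, $U''$ evaluated at $Y(t)$. For a periodic weight $\omega$ bounded in $C^1$, integration by parts gives
\begin{equation}\label{parts}
-\int\omega\,(\partial_y^2\tilde a)\,\overline{\tilde a}\,dt=\int\frac{\omega}{(Y')^2}\,|\tilde a'|^2\,dt+O(\|\tilde a'\|\,\|\tilde a\|).
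\end{equation}
Our curves will be uniformly smooth and will satisfy $\Ree (Y')^{-2}\ge c$. Applying \eqref{parts} with $\omega=1$ to the equation $(k^2-\partial_y^2)\tilde\psi=\tilde a$, we obtain for large $k$
\begin{equation}\label{green}
\|\tilde\psi\|\le2k^{-2}\|\tilde a\|.
\end{equation}
We first show that the real eigenvalues lie far to the right.

\begin{lemma}\label{real}
There are $c_0,\mu_1>0$ such that, for real $\mu\ge\mu_1$ and $k\ge m/2$, every real eigenvalue of $L_k(\mu)$ is larger than $k^2+c_0\mu k$.
\end{lemma}
\begin{proof}
Let $\beta$ be a smooth odd function supported in small neighbourhoods of $\pm\frac\pi2$, with $\beta\ge0$ on $[0,\pi]$ and $\beta(\frac\pi2)=1$. We take $Y(t)=t+i\tau\beta(t)$. Since $U'=\mp1$ near $\pm\frac\pi2$, we have $iU(Y(t))=iU(t)+\tau|\beta(t)|$. Let $\omega=1-iU(t)$. We fix $\tau>0$ so small that $\Ree(Y')^{-2}\ge\frac12$ and $\Ree\big(\omega(Y')^{-2}\big)\ge\frac12$. Moreover,
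$$
\Ree\big(\omega\, iU(Y)\big)=U^2+\tau|\beta|\ge c.
$$
Let $k^2+E$ be a real eigenvalue. We multiply the deformed equation by $\omega\overline{\tilde a}$, integrate and take the real part. By \eqref{bounds}, \eqref{parts} and \eqref{green}, we get
$$
E\ge c\mu k-C-C\mu k\,\frac b{k^2},
$$
and the assertion follows.
\end{proof}

To follow the lowest eigenvalues along imaginary $\mu$, we need a lower bound for the gaps of a Sturm-Liouville problem.

\begin{lemma}\label{gap}
Let $q$ be smooth and non-decreasing on $[0,\pi]$, with $q(0)=0$. If $E<E'$ are two Dirichlet or two Neumann eigenvalues of $-\partial_y^2+q$, then $E'-E\ge c(1+E')^{-1/4}$ with an absolute constant $c>0$.
\end{lemma}
\begin{proof}
Let $\phi_0$ and $\phi$ be real eigenfunctions for $E$ and $E'$ with the same Cauchy data at $y=0$. Set $v=\phi-\phi_0$ and $M=(E'-E)\max|\phi|$. Then $|v''+(E-q)v|\le M$. Let $y_*$ be the largest point of $[0,\pi]$ at which $q\le E$. On $[0,y_*]$, the function $e=(v')^2+(E-q)v^2$ satisfies $e(0)=0$ and $e'\le2M\sqrt e$, because $q'\ge0$. Hence $|v'|\le\pi M$ and $|v|\le\pi^2M$ there. On $[y_*,\pi]$ the maximum principle applies, and comparison with $\pi^2M+\frac M2(\pi^2-(\pi-y)^2)$ gives $|v|\le2\pi^2M$. Since $\phi$ is orthogonal to $\phi_0$ and $\|\phi'\|^2\le E'\|\phi\|^2$, we conclude that
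$$
\|\phi\|\le\|v\|\le C(E'-E)\max|\phi|\le C(E'-E)(1+E')^{1/4}\|\phi\|.\qedhere
$$
\end{proof}

The next statement is the key estimate of the paper.

\begin{proposition}\label{track}
For sufficiently large $\Lambda$ and sufficiently small $\eb>0$, both independent of $b$, and for $m\ge m_0(b,\Lambda)$, the following holds. Let
$$
k\ge m/2,\qquad 1\le d\le6\sqrt k,\qquad \Lambda\le\mu\le\eb m^3,
$$
and consider $L_k$ in one of the sectors. Let $\gamma$ be the path formed by the segment $[0,i\Lambda]$, the quarter of the circle from $i\Lambda$ to $\Lambda$, and the segment $[\Lambda,\mu]$. Take any path from $0$ to $\mu$ which is sufficiently close to $\gamma$ and along which all eigenvalues are simple. Then the $d$ lowest eigenvalues of $L_k(0)$ continue along it to eigenvalues $z_1,\dots,z_d$ of $L_k(\mu)$ with
\begin{equation}\label{shallow}
\Ree z_j\le k^2+82k\sqrt\mu.
\end{equation}
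\end{proposition}
\begin{proof}
For $\mu'\in\gamma$ we put $\zeta=-i\mu'k$ and $W=2-U$. Then
$$
L_k(\mu')=k^2+2i\mu'k+T(\zeta),\qquad T(\zeta):=-\partial_y^2+\zeta W+\zeta W''G_k.
$$
The function $W$ is non-decreasing on $[0,\pi]$, $0\le W\le4$, and $W=y^2$ for $|y|\le0.2$. We fix an even integer $n\in[80\sqrt k,82\sqrt k]$.

\emph{The imaginary segment.} Here $0\le\zeta\le\Lambda k$. Let $E_1<E_2<\dots$ be the eigenvalues of the self-adjoint operator $-\partial_y^2+\zeta W$ in our sector. They are its Neumann or Dirichlet eigenvalues on $[0,\pi]$. We have $E_{d+1}\le(d+1)^2+4\zeta\le C\Lambda k$, so Lemma \ref{gap} gives $E_{d+1}-E_d\ge c(\Lambda k)^{-1/4}$. The norm of $\zeta W''G_k$ is at most $C\Lambda b/k$, which is much smaller if $m$ is large. Therefore the first $d$ eigenvalues of $T(\zeta)$ remain separated from the others on the whole segment, and lie within distance $1$ of $[0,E_d]$.

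At the end point $\zeta=\Lambda k$, we apply the min-max principle with test functions from $H^1_0(0,l)$, where $l^2=d/\sqrt\zeta\le6/\sqrt\Lambda$. This gives
$$
E_d\le(\pi d/l)^2+\zeta l^2=(\pi^2+1)\,d\sqrt\zeta\le66\sqrt{k\zeta}.
$$
Hence these $d$ eigenvalues lie in the disc $|E|<n|\zeta|^{1/2}$.

\emph{The rest of the path.} Here $-\frac\pi2\le\arg\zeta\le0$ and $\Lambda k\le|\zeta|\le8\eb k^4$. We claim that $T(\zeta)$ has no eigenvalue $E$ with $|E|=n|\zeta|^{1/2}$. Note that such an $E$ satisfies $|E|\le82\Lambda^{-1/2}|\zeta|$.

Fix $t_0>0$ and a smooth even function $\beta$ with values in $[0,1]$, such that $\beta=1$ for $|t|\le2t_0$, $\beta=0$ for $|t|\ge0.1$ and $|t\beta'|\le\frac14$. This is possible if $t_0$ is small. We set
$$
\vartheta:=-\tfrac14\arg\zeta\in[0,\tfrac\pi8],\qquad Y(t):=te^{i\vartheta\beta(t)}.
$$
Then $\arg(Y')^{-2}\in[-\frac{5\pi}{16},\frac\pi{16}]$. The potential $\zeta W(Y(t))$ has modulus $|\zeta|W(t)$ and argument $-4\vartheta+2\vartheta\beta\in[-\frac\pi2,0]$. Assume that $E$ is an eigenvalue, and normalize the deformed eigenfunction by $\|\tilde a\|=1$. Using \eqref{parts} with $\omega=e^{i\pi/4}$, together with \eqref{bounds} and \eqref{green}, we obtain
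\begin{equation}\label{coer}
\|\tilde a'\|^2+|\zeta|\int W|\tilde a|^2dt\le C\Big(|E|+1+\frac{b|\zeta|}{k^2}\Big)\le\delta|\zeta|,
\end{equation}
where $\delta:=C(\Lambda^{-1/2}+bk^{-2})$. Let $\chi_0\in C_0^\infty(-2t_0,2t_0)$ be equal to $1$ on $[-t_0,t_0]$. Then \eqref{coer} gives $\|(1-\chi_0)\tilde a\|\le C\sqrt\delta$. On the support of $\chi_0$ we have $W''=2$ and
$$
-\partial_y^2+\zeta W=e^{-2i\vartheta}\big(-\partial_t^2+|\zeta|t^2\big)=:\mathcal H.
$$
Consequently, by \eqref{green} and \eqref{coer},
$$
\|(\mathcal H-E)\chi_0\tilde a\|\le C\big(\|\tilde a'\|+1+|\zeta|k^{-2}\big)\le C(\sqrt\delta+\sqrt\eb)\,|\zeta|^{1/2}.
$$
The operator $\mathcal H$ is normal in $L^2(\R)$, and the moduli of its eigenvalues are the odd multiples of $|\zeta|^{1/2}$. Since $n$ is even, $E$ is at distance at least $|\zeta|^{1/2}$ from them. Thus $1=\|\tilde a\|\le C(\sqrt\delta+\sqrt\eb)$, which is false for large $\Lambda$ and $m$ and small $\eb$. The claim is proved.

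Both separation properties persist in a neighbourhood of the corresponding part of $\gamma$. Hence the continued eigenvalues of $T$ end in the disc $|E|<n\sqrt{\mu k}$, which gives \eqref{shallow}.
\end{proof}

From now on $\Lambda$ is also so large that $\Lambda\ge\mu_1$ and $82<c_0\sqrt\Lambda$. Then the eigenvalues in \eqref{shallow} lie to the left of all real eigenvalues. It remains to exclude resonances.

\begin{definition}\label{reg}
Let $L(\mu)$ be a family of operators with compact resolvent. A value $\mu\in\C$ is \emph{regular} if the number $1$ and the eigenvalues of $L(\mu)$, repeated according to their algebraic multiplicities, are linearly independent over $\mathbb Q$. In particular, all eigenvalues are then simple.
\end{definition}

\begin{proposition}\label{indep}
The function $V$ in \eqref{prof} can be chosen so that, for every $k\ge1$ and in each sector, all but countably many $\mu\in\C$ are regular for $L_k(\mu)$.
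\end{proposition}
\begin{proof}
Fix $k$ and a sector. The eigenvalues $\rho_j=k^2+j^2$ of $L_k(0)$ in the sector are simple. Write $U=\sum_{p\text{ odd}}U_pe^{ipy}$ with $U_{-p}=U_p\in\R$. Then
$$
(U+U''G_k)e^{ijy}=\sum_{p\text{ odd}}U_p\Big(1-\frac{p^2}{\rho_j}\Big)e^{i(j+p)y}.
$$
Since $p$ is odd, the first order corrections vanish. Thus the eigenvalues satisfy $z_j(\mu)=\rho_j+\mu^2\mathcal Q_j(U)+O(\mu^3)$, where
\begin{gather*}
\mathcal Q_j(U)=\sum_{p\text{ odd}}\big(c_j(p)U_p^2+\tilde c_j(p)U_pU_{p+2j}\big),\\
c_j(p)=\frac{k^2}{p(p+2j)}\Big(1-\frac{p^2}{\rho_j}\Big)\Big(1-\frac{p^2}{\rho_{j+p}}\Big).
\end{gather*}
The functions $\tilde c_j$ describe the transition from $-j$ to $j$. They are rational, and $\tilde c_0=0$. For $j\ge1$, the only positive pole of $c_j(p)+c_j(-p)$ is $p=2j$. This is a genuine pole, since $k^2\ne3j^2$. For $j=0$ this function is non-zero and has no positive poles. Hence the functions $c_j(p)+c_j(-p)$ are linearly independent.

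Let $\mathcal Q=\sum n_j\mathcal Q_j$ be a finite non-trivial combination with integer coefficients. We show that $\mathcal Q$ does not vanish identically on the space of smooth profiles $V$ whose support in $[0,\frac\pi2]$ lies in $[0.25,0.35]$. Up to finitely many terms,
$$
\mathcal Q(V)=\sum_{r=0}^{r_0}\ \sum_{p\ge p_0,\ p\text{ odd}}C_r(p)V_pV_{p+2r},
$$
where the functions $C_r$ are rational and $C_0\not\equiv0$. Let $l\in\mathbb Z$ be their largest degree, so that $C_r(p)=\alpha_rp^l+O(p^{l-1})$ and not all $\alpha_r$ vanish. We take $V=\phi(y)\cos Py$, where $P$ is odd and $\phi$ is smooth, even and $\pi$-periodic, with the required support. Then
$$
\lim_{P\to\infty}P^{-l}\mathcal Q(V)=\frac1{8\pi}\int_{-\pi}^\pi\phi^2\sum_r\alpha_r\cos2ry\,dy.
$$
The limit is non-zero if $\phi$ is concentrated near a point where the trigonometric polynomial does not vanish, and near the images of this point under the symmetries. Therefore $\mathcal Q(U)$ is a non-constant continuous polynomial in $V$, and it is non-zero on an open dense set. There are countably many choices of $k$, the sector and $(n_j)$. By the Baire theorem, there is an arbitrarily small $V$ such that $\mathcal Q(U)\ne0$ for all of them. We fix such a $V$.

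Let $M>0$. For all large integers $n$, the circle $|z-k^2|=n^2+n$ lies in the resolvent set of $L_k(\mu)$ whenever $|\mu|<M$, because the perturbation is bounded. Symmetric polynomials of the eigenvalues inside this circle are holomorphic in $\mu$. For integers $n_*$ and $(n_j)\ne0$, consider the product of $n_*+\sum n_jz_{\pi(j)}(\mu)$ over all permutations $\pi$ of these eigenvalues. It is holomorphic for $|\mu|<M$. By the choice of $V$, none of its factors vanishes identically near $\mu=0$. Hence it has countably many zeros. Every non-regular $\mu$ is a zero of one of countably many such products, and the proposition is proved.
\end{proof}

\section{Rotating planes: an abstract scheme}

In this section we prove the abstract result which rules out invariant graphs. Let $X$ be a complex Hilbert space and let $A_0$ be a positive self-adjoint operator with compact inverse. We assume that its eigenvalues $\rho_1<\rho_2<\dots$ are simple, and fix an orthonormal basis of eigenvectors $e_j$. Let $\mathcal J$ be the complex conjugation in this basis, let $P$ be the orthoprojector to $e_1,\dots,e_d$, and let $X^\sigma:=D(A_0^{\sigma/2})$. We consider the equation
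\begin{equation}\label{abs}
\Dt a+A_0a+\mu D(t)a=0,\qquad t\in\R.
\end{equation}
The operators $D(t)$ commute with $\mathcal J$, vanish for $t\le T$ with some $T<0$, and form a continuous family in $\mathcal L(X^\sigma,X^{\sigma-3/2})$ for some $\sigma\ge0$. For $t\ge0$ we assume that
\begin{equation}\label{tail}
D(t)=\sum_{n=0}^\infty e^{-nt}D_n,\qquad\sum_{n=0}^\infty\|D_n\|_{\mathcal L(X,X)}<\infty.
\end{equation}
Nothing else is assumed for $T<t<0$. We set $L(\mu):=A_0+\mu D_0$. Let $a_j(t)$, $1\le j\le d$, be the solution of \eqref{abs} equal to $e^{-\rho_jt}e_j$ for $t\le T$, and let $\mathcal E_\mu$ be the $d$-dimensional space of solutions spanned by the $a_j$. For fixed $t$, each $a_j(t)$ is an entire function of $\mu$, by Picard iteration.

\begin{theorem}\label{rot}
Let $d$ be odd and let all but countably many $\mu\in\C$ be regular for $L(\mu)$. Let $I\subset\R$ be an interval and let $r_*:I\to\R$ be continuous. Assume that for every regular $\mu\in I$:

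1. $L(\mu)$ has no real eigenvalues in $(-\infty,r_*(\mu)]$.

2. There is a path from $0$ to $\mu$, all of whose points except the first one are regular, along which $\rho_1,\dots,\rho_d$ continue to eigenvalues with real parts less than $r_*(\mu)$.

Then, for all but countably many $\mu\in I$, there is no constant $K$ such that
\begin{equation}\label{cone}
\|a(t)\|\le K\|Pa(t)\|\quad\text{for all }a\in\mathcal E_\mu\text{ and }t\ge0.
\end{equation}
\end{theorem}

We define the \emph{rate} of a solution $a$ as the supremum of all $r$ for which $e^{rt}\|a(t)\|$ is bounded on $t\ge0$. The following lemma is of a standard type, cf. \cite{AN}.

\begin{lemma}\label{asym}
Let $\mu\in\C$ be regular.

1. If a solution $a$ has finite rate $r$, then $a(t)=e^{-tL(\mu)}v+o(e^{-rt})$, where $v\ne0$ is a linear combination of eigenvectors whose eigenvalues have real part $r$.

2. For every eigenvalue $z$ there is a linear functional $\ell_z$ on solutions such that
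\begin{equation}\label{ell}
\ell_z(a)=e^{zt}\big(\varphi_0(a(t))+O(e^{-t}\|a(t)\|)\big),\qquad t\ge1,
\end{equation}
where $\varphi_0\in X^*$ is a left eigenvector for $z$. When $z$ and $\varphi_0$ are continued analytically to a small neighbourhood of $\mu$, these functionals are still defined, and $\ell_z(a_j)$ is holomorphic there.
\end{lemma}
\begin{proof}
We have $\Dt a+L(\mu)a=O(e^{-(r+1/2)t})$. Take $\delta\in(0,\frac12)$ such that no eigenvalue has real part in $(r,r+\delta]$. By the variation of constants formula, the component of $a$ along an eigenvector with $\Ree z\le r$ equals $c_ze^{-zt}+O(e^{-(r+1/2)t})$, and the remaining spectral component is $O(e^{-(r+\delta)t})$. By the definition of $r$, we have $c_z=0$ for $\Ree z<r$, and not all $c_z$ vanish. This proves the first assertion.

For the second one, we solve the adjoint equation by the Frobenius series
$$
\varphi(t)=e^{zt}\sum_{n=0}^\infty e^{-nt}\varphi_n,\qquad \varphi_n:=-\mu\sum_{l=1}^n\varphi_{n-l}D_l\,(L(\mu)-z+n)^{-1},\quad n\ge1.
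$$
The resolvents exist because $\mu$ is regular, and their norms are $O(1/n)$ as $n\to\infty$. Both properties hold uniformly in a neighbourhood of $\mu$. By \eqref{tail}, the functionals $\varphi_n$ are uniformly bounded, so the series converges for $t>0$ and is holomorphic in $\mu$. For every solution $a$, the number $\ell_z(a):=\varphi(t)(a(t))$ does not depend on $t$, and \eqref{ell} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rot}]
For eigenvalues $z_1,\dots,z_d$ we set $\Delta:=\det\big(\ell_{z_i}(a_j)\big)$. Whether $\Delta$ vanishes does not depend on the normalization of the left eigenvectors.

\emph{Small $\mu$.} Let $\mu\in\C$ be small and regular, and let $z_i$ be the eigenvalue close to $\rho_i$. We show that $\Delta\ne0$. Let $\bar\rho=\frac12(\rho_d+\rho_{d+1})$ and $\mathcal V(a)=\|Pa\|^2-\|(1-P)a\|^2$. Since $\mu$ is small, $\mathcal V(a(0))>0$ for all non-zero $a\in\mathcal E_\mu$. Moreover, for $t\ge0$,
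$$
\frac12\frac d{dt}\mathcal V(a)+\bar\rho\,\mathcal V(a)\ge\Big(\frac{\rho_{d+1}-\rho_d}2-|\mu|\,\|D(t)\|\Big)\|a\|^2\ge0.
$$
Thus the rate of $a$ is at most $\bar\rho$. The only eigenvalues with real part at most $\bar\rho$ are $z_1,\dots,z_d$. Hence the vector $v$ in Lemma \ref{asym} has a non-zero component corresponding to some $z_i$. Letting $t\to\infty$ in \eqref{ell}, we get $\ell_{z_i}(a)\ne0$. As $a$ is arbitrary, $\Delta\ne0$.

\emph{Analytic continuation.} Let $\mu_*\in I$ be regular. We continue $z_1,\dots,z_d$ and $\Delta$ along the path given by the second assumption. This produces a function $\Delta$ which is holomorphic near $\mu_*$ and does not vanish identically. For all $\mu\ne\mu_*$ in $I$ close to $\mu_*$, we then have $\Delta(\mu)\ne0$ and $\Ree z_i(\mu)<r_*(\mu)$. By \eqref{ell}, a solution with $\ell_z(a)\ne0$ has rate at most $\Ree z$. Therefore, for such $\mu$,
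\begin{equation}\label{slow}
\text{every non-zero }a\in\mathcal E_\mu\text{ has rate less than }r_*(\mu).
\end{equation}
In particular, the regular points of $I$ at which \eqref{slow} fails are isolated from each other. Thus all but countably many $\mu\in I$ are regular and satisfy \eqref{slow}.

\emph{Rotation.} We fix such a $\mu$ and assume that \eqref{cone} holds. Choose a basis of $\mathcal E_\mu$ adapted to the filtration by rates, and let $r$ be the sum of the rates of its elements. The corresponding vectors $v$ from Lemma \ref{asym} are linearly independent. Hence
\begin{equation}\label{wedge}
e^{rt}\,a_1(t)\wedge\dots\wedge a_d(t)=\sum_Sc_Se^{-i\omega_St}\,v_S+o(1),\qquad\omega_S:=\sum_{z\in S}\Imm z.
\end{equation}
Here $S$ runs over finitely many sets of $d$ eigenvalues with real parts less than $r_*(\mu)$, $v_S$ is the exterior product of the corresponding eigenvectors, and not all $c_S$ vanish. The $v_S$ are linearly independent, so the norm of \eqref{wedge} is bounded away from zero for large $t$.

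Since $\mu$ is real, $L(\mu)$ commutes with $\mathcal J$ and its spectrum is invariant under complex conjugation. By the first assumption, each $S$ consists of non-real numbers. Since $d$ is odd, $S\ne\bar S$. The regularity of $\mu$ now gives
$$
2i\omega_S=\sum_{z\in S}z-\sum_{z\in\bar S}z\ne0.
$$
Let $J(t):=\det\big((a_j(t),e_i)\big)_{i,j\le d}$. By \eqref{wedge}, $e^{rt}J(t)$ equals, up to $o(1)$, a finite sum of exponentials with non-zero frequencies. Hence its average over $[0,t]$ tends to zero as $t\to\infty$. On the other hand, $J(t)$ is real, because $\mathcal Ja_j=a_j$. Moreover, \eqref{cone} implies
$$
|J(t)|\ge K^{-d}\|a_1(t)\wedge\dots\wedge a_d(t)\|.
$$
Thus, for large $t$, the continuous function $e^{rt}J(t)$ is bounded away from zero and has constant sign. This contradiction proves the theorem.
\end{proof}

\section{Non-existence of an inertial manifold: the case of Navier-Stokes equations}

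In this section we apply Theorem \ref{rot} to the prepared equation \eqref{prep}. We first choose the force. Let $0<\nu_1<\nu_2$ be given, and let $R_0$, $\Lambda$ and $\eb$ be the constants of Section 3. We fix $b\ge R_0$ so large that $\nu_2R_0\le\eb\nu_1b$, then a sufficiently large $m$, and then $V$ as in Proposition \ref{indep}. With the profile \eqref{prof}, we set
\begin{equation}\label{force}
\mu_0:=\frac{\nu_2R_0m^3}b,\qquad u_*:=\mu_0\,(U(y),0),\qquad g:=Au_*=-\mu_0\,(U''(y),0).
\end{equation}
For $\nu\in[\nu_1,\nu_2]$, the Reynolds number $\mu:=\mu_0/\nu$ satisfies
$$
\Lambda\le R_0m^3/b\le\mu\le\eb m^3.
$$
The linearization of \eqref{prep} at $u_*$ acts on the perturbations \eqref{class} by the operator $L_k(\mu)$.

Let $(F,\chi)$ be an admissible cut-off. We put $u_\infty=u_*$ if $\chi\equiv1$ and $u_\infty=0$ otherwise. For $\|u\|_{H^s}\ge R'$, equation \eqref{prep} reads $\Dt u+A(u-u_\infty)=0$. Therefore, for every non-zero trigonometric polynomial $p\in H$, there is a unique solution $u_p(t)$, $t\in\R$, such that
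$$
u_p(t)=u_\infty+e^{-tA}p\quad\text{for all sufficiently negative }t.
$$
The next lemma shows that an IM must have large dimension and must contain many of these solutions. Solutions of the NSE with prescribed backward growth were studied in \cite{CFKM}.

\begin{lemma}\label{flat}
Let $\nu\in[\nu_1,\nu_2]$ and let $\mathcal M$ be an $N$-dimensional inertial manifold for \eqref{prep}. Then $N\ge1$ and $\lambda_N\ge m^2$. Moreover, $u_p(t)\in\mathcal M$ for all $t\in\R$ whenever $p\ne0$ is a combination of eigenvectors of $A$ with eigenvalues less than $\lambda_N$.
\end{lemma}
\begin{proof}
Let $K_0$ be the Lipschitz constant of $\Phi$. The difference $w$ of any two points of $\mathcal M$ satisfies
\begin{equation}\label{lip}
\|Q_Nw\|_{H^s}\le K_0\|P_Nw\|_{H^s}.
\end{equation}
The local unstable manifold of $u_*$ belongs to the attractor and is tangent to the unstable subspace of the linearization, see \cite{Hen}. Hence \eqref{lip} holds on this subspace. By Lemma \ref{unst}, it contains a non-zero vector of the form \eqref{class} with $k=m$. Since $P_N$ cannot annihilate this vector, $\lambda_N\ge m^2$.

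Next, take $T$ so negative that $\xi(t):=P_Nu_\infty+e^{-tA}p$ satisfies $\|\xi(t)\|_{H^s}>R'$ for all $t\le T$. Then $\xi$ solves, for $t\le T$, the ODE obtained by substituting $u=\xi+\Phi(\xi)$ into \eqref{prep} and applying $P_N$. This ODE has a Lipschitz right-hand side and $\mathcal M$ is invariant. Therefore $u(t)=\xi(t)+\Phi(\xi(t))$ solves \eqref{prep} for $t\le T$. The function $q=Q_N(u-u_\infty)$ satisfies $\Dt q+Aq=0$, and so
$$
\|q(T)\|_{H^s}\le e^{-\lambda_N(T-t)}\|q(t)\|_{H^s}\le Ce^{-\lambda_N(T-t)}\big(1+\|e^{-tA}p\|_{H^s}\big).
$$
The right-hand side tends to zero as $t\to-\infty$. Hence $u_p(T)=u(T)\in\mathcal M$ for all sufficiently negative $T$, and the invariance of $\mathcal M$ finishes the proof.
\end{proof}

We single out the solution $v:=u_{p_0}$ with $p_0=(\cos y,0)$.

\begin{lemma}\label{shear}
The solution $v$ lies in $\Sigma$ and does not depend on $\nu$. There is $t_1$ such that $\|v(t)\|_{H^s}<R$ and $v(t)=u_*+e^{-(t-t_1)A}(v(t_1)-u_*)$ for $t\ge t_1$.
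\end{lemma}
\begin{proof}
Since $F$ vanishes on $\Sigma$, the function $v$ is the solution of the equation $\Dt v+Av=\chi(\|v\|_{H^s})Au_*$ in $\Sigma$, which does not contain $\nu$. Thus
$$
v(t)=e^{-t}p_0+\int_{-\infty}^t\chi(\|v(\tau)\|_{H^s})\,e^{-(t-\tau)A}Au_*\,d\tau.
$$
Since $0\le\chi\le1$, each Fourier coefficient of the integral is bounded in modulus by the corresponding coefficient of $u_*$. Hence $\|v(t)\|_{H^s}<R$ for large $t$, and then $\chi=1$.
\end{proof}

We can now state and prove the main result of the paper.

\begin{theorem}\label{main}
For any $0<\nu_1<\nu_2$ there is a shear field $g\in C^\infty(\T^2)$ of zero mean with the following property. For every $s\ge1$ and every admissible cut-off, the prepared Navier-Stokes equations \eqref{prep} with the stationary force $f=\nu g$ have no inertial manifold, of any dimension, for all $\nu\in[\nu_1,\nu_2]$ outside of a countable set. In particular, this holds for equation \eqref{fst}.
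\end{theorem}
\begin{proof}
We take $g$ from \eqref{force}. It suffices to show that, for each fixed $N$, an $N$-dimensional IM exists for at most countably many $\nu$. By Lemma \ref{flat}, we may assume that $\lambda:=\lambda_N\ge m^2$.

\emph{Choice of the sector.} Consider the four largest integers $k$ with $k^2<\lambda$. Their squares take all of the values $0$, $1$ and $4$ modulo $8$. The numbers $\lambda$, $\lambda-1$ and $\lambda-4$ cannot all be squares modulo $8$. Hence we can fix one of these $k$ for which $\lambda-k^2$ is not a perfect square. Then $k\ge m-4\ge m/2$ and $\lambda-k^2\le8k+16\le24k$.

On the fields \eqref{class}, the projector $P_N$ keeps exactly the modes $e^{ijy}$ with $|j|\le j_*:=\lfloor\sqrt{\lambda-k^2}\rfloor$. This does not depend on the ordering of the eigenvectors with eigenvalue $\lambda$, since $k^2+j^2\ne\lambda$ for all $j$. The rank of $P_N$ is $j_*+1$ in the even sector and $j_*$ in the odd one. Let $X$ be the sector in which this rank $d$ is odd. Then $1\le d\le6\sqrt k$.

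\emph{Linearization along $v$.} We shift time so that $t_1=-1$ in Lemma \ref{shear}, and consider the equation
\begin{equation}\label{lin}
\Dt w+Aw+\nu^{-1}F'(v(t))w=0.
\end{equation}
Since $F'(v(t))$ commutes with $\Gamma$, this equation restricts to the fields \eqref{class} with $a\in X$. There it has the form \eqref{abs} with $A_0=k^2-\partial_y^2$, $\sigma=s-1$ and $\mu=\mu_0/\nu$, where $D(t)$ represents $\mu_0^{-1}F'(v(t))$. By Lemma \ref{shear}, $D(t)$ does not depend on $\nu$. It commutes with $\mathcal J$ and vanishes for large negative $t$. For $t\ge0$, the profile of $\mu_0^{-1}v(t)$ is
$$
U(y)+\sum_{p\ge1,\ p\text{ odd}}\gamma_pe^{-p^2t}\cos py,\qquad |\gamma_p|\le Ce^{-p^2}.
$$
Hence \eqref{tail} holds and $L(\mu)=L_k(\mu)$.

We check the assumptions of Theorem \ref{rot} with $I=[\mu_0/\nu_2,\mu_0/\nu_1]$ and $r_*(\mu)=k^2+c_0\mu k$. The set of non-regular values is countable by Proposition \ref{indep}. The first assumption is Lemma \ref{real}. The second one follows from Proposition \ref{track}, since the path $\gamma$ can be approximated by paths with the same end points whose interior points avoid a given countable set. Thus \eqref{cone} fails for all but countably many $\nu\in[\nu_1,\nu_2]$.

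\emph{The cone condition.} It remains to show that \eqref{cone} holds if an $N$-dimensional IM $\mathcal M$ exists. Let $w$ be the solution of \eqref{lin} corresponding to some $a\in\mathcal E_\mu$. For large negative $t$, it is a solution of the Stokes equation which involves only eigenvalues less than $\lambda$. Let $u^\delta$ be the solution of \eqref{prep} equal to $v+\delta w$ for large negative $t$. By Lemma \ref{flat}, both $v(t)$ and $u^\delta(t)$ belong to $\mathcal M$.

Since $F$ is differentiable at $v(t)$ and $w(t)$ is orthogonal to $v(t)$, we have
$$
F(v+\delta w)=\delta F'(v)w+o(\delta),\qquad\chi(\|v+\delta w\|_{H^s})=\chi(\|v\|_{H^s})+o(\delta)
$$
for every $t$. The remainders are $O(\delta)$ locally uniformly in $t$, because $F$ and $\chi$ are Lipschitz. The variation of constants formula, dominated convergence and the singular Gronwall inequality \cite{Hen} now give $(u^\delta(t)-v(t))/\delta\to w(t)$ in $H^s$ as $\delta\to0$. Therefore $w(t)$ satisfies \eqref{lip} for all $t$. Since $s\ge1$ and $P_N$ has finite rank, this implies \eqref{cone}. The theorem is proved.
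\end{proof}

\begin{remark}
The normalization $f=\nu g$ serves only to keep the laminar flow fixed. One may instead fix the force $f=g$ and use the cut-off $\theta(\nu\|Au\|)$ in \eqref{fst}. The substitution $\tilde u=\nu u$ then leads to \eqref{prep} with $\nu^2$ in place of $\nu$, so the conclusion holds for all but countably many $\nu^2\in[\nu_1,\nu_2]$.
\end{remark}

\begin{remark}
To conclude, we consider the Leray-$\alpha$ and the Navier-Stokes-$\alpha$ models on the torus $\T^3$ with coordinates $(x,y,z)$. Their non-linearities $B(u,u)$ are the Leray projections of
$$
(\bar u\cdot\nabla)u\qquad\text{and}\qquad(\bar u\cdot\nabla)u+\sum_{j=1}^3u^j\nabla\bar u^j,\qquad\text{where }\ \bar u=(1-\alpha^2\Delta)^{-1}u.
$$
For $\alpha=0$ both reduce to the 3D NSE. We keep Definitions \ref{adm} and \ref{im}, take $s\ge2$, and add to $\Gamma$ the shifts in $z$ and the reflection $z\mapsto-z$.
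\end{remark}

\begin{theorem}
For each of these two models and each $\alpha\ge0$ there are a shear field $g\in C^\infty(\T^3)$ and $\nu_0>0$ with the following property. For every admissible cut-off and all but countably many $\nu\in(0,\nu_0]$, equation \eqref{prep} has no inertial manifold with $\lambda_N>16$.
\end{theorem}
\begin{proof}
We take $U=U_0+V$ and define $u_*$ by $\bar u_*=(U,0,0)$. Instead of \eqref{class}, we use the perturbations $w=(0,0,\Ree(a(y)e^{ikx}))$. This class is preserved by all operators commuting with $\Gamma$. In both models, the linearization at $u_*$ acts on $a$ by
$$
k^2-\partial_y^2+i\mu kU,\qquad\mu=1/\nu,
$$
which is \eqref{os} without the term $U''G_k$. In Lemma \ref{real} and Proposition \ref{track}, the restrictions $k\ge m/2$ and $\mu\le\eb m^3$ were needed only to control this term. Hence these statements now hold for all $k\ge1$ and $\mu\ge\Lambda$. Proposition \ref{indep} holds with the same proof, where now $c_j(p)+c_j(-p)=2k^2/(p^2-4j^2)$. Lemma \ref{shear} and the second assertion of Lemma \ref{flat} do not change. For $\lambda_N>16$, the four values of $k$ in the proof of Theorem \ref{main} are positive, and that proof applies with $\nu_0=1/\Lambda$.
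\end{proof}

For the modified Leray-$\alpha$ model, the corresponding operator contains the term $i\mu kU(1+\alpha^2(k^2-\partial_y^2))^{-1}$ in place of $i\mu kU$. Its norm tends to zero as $k\to\infty$, so the eigenvalues in each sector stay real for large $k$ and no rotation occurs. This agrees with the existence of inertial manifolds of arbitrarily large dimension proved in \cite{K}.

\end{document}
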